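\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{condition}[theorem]{Condition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\le{\leqslant}
\def\ge{\geqslant}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\Sm}{\mathcal{S}}
\newcommand{\Hs}{\mathfrak{H}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Op}{\operatorname{Op}}

\begin{document}

\title[The KdV limit over a periodic bottom]{The Korteweg--de Vries limit \\ for capillary-gravity waves \\ over a periodic bottom}
\author{Claude}
\date{Autonomous unpublished manuscript}

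\begin{abstract}
We consider the full two-dimensional water wave equations with gravity and surface tension over a periodic bottom. The period is comparable with the depth, and neither the height nor the slope of the bottom is assumed to be small. For prepared waves of length $\eps^{-1}$ and amplitude $\eps^2$, we prove that the solution exists up to the time $T_0\eps^{-3}$ and splits, with relative error $O(\eps)$, into two counterpropagating waves governed by Korteweg--de Vries equations. The coefficients of these equations are threshold characteristics of the linearized operator. Existence on times of order $\eps^{-3}$ is also proved for an arbitrary Lipschitz bottom of bounded depth, periodic or not.
\end{abstract}

\maketitle

\section*{Introduction}

This paper deals with a nonlinear homogenization problem: the propagation of long water waves over a bottom with periodic microstructure. For the theory of water waves and their asymptotic models we refer to the book \cite{La}. Our approach is spectral. It goes back to the treatment of homogenization as a threshold effect by Birman and Suslina \cite{BSu}, as developed for hyperbolic equations by Dorodnyi and Suslina \cite{DSu}.

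\subsection{The class of problems}
Let $h$ be a Lipschitz function on $\R$ such that $0<h_1\le h(x)\le h_2$. An ideal fluid in irrotational motion fills the domain
$\Omega_\eta=\{(x,y): -h(x)<y<\eta(x)\}$.
Given a function $u$ on $\R$, let $\Psi$ be the finite energy solution of the problem
\begin{equation}\label{stream}
\Delta\Psi=0\ \text{ in }\Omega_\eta,\qquad \Psi|_{y=-h}=0,\qquad (\Psi_y-\eta_x\Psi_x)|_{y=\eta}=u .
\end{equation}
Put $K(\eta)u:=\Psi|_{y=\eta}$. Thus $\Psi$ is the stream function and $q=K(\eta)u$ is the volume flux. With unit gravity and surface tension $\sigma>0$, the water wave equations are
\begin{equation}\label{WW}
\left\{
\begin{aligned}
&\eta_t+q_x=0,\qquad q=K(\eta)u,\\
&u_t+\partial_x\biggl(\eta-\sigma\,\partial_x\frac{\eta_x}{\sqrt{1+\eta_x^2}}
+\frac{u^2+2\eta_xuq_x-q_x^2}{2(1+\eta_x^2)}\biggr)=0 .
\end{aligned}\right.
\end{equation}
This is Zakharov's system \cite{Z}, written for $u=\psi_x$, where $\psi$ is the trace of the velocity potential. The usual Dirichlet--Neumann operator is $G(\eta)\psi=-q_x$.

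We fix $h$ and $\sigma$ and study waves of length $\eps^{-1}$ and amplitude $\eps^2$, as $\eps\to0$. Nonlinearity and dispersion act on such waves at times of order $\eps^{-3}$.

\subsection{Flat and slowly varying bottoms}
For a flat bottom, the Korteweg--de Vries (KdV) approximation was justified by Craig \cite{Cr} and by Schneider and Wayne \cite{SW1}, and with surface tension in \cite{SW2}; see also \cite{BCL,AL}. Uneven bottoms were admitted in \cite{Ig,Ch}. For large variations of the depth, M\'esognon-Gireau \cite{MG} used surface tension to obtain a lifespan inversely proportional to the amplitude; his work extends a result of Bresch and M\'etivier \cite{BM}. In these papers the bottom varies on a scale not shorter than the wavelength, so that each derivative in $x$ brings a factor $\eps$.

\subsection{Periodic bottoms}
Suppose now that $h$ has period $1$. The KdV equation for this case was derived formally by Rosales and Papanicolaou \cite{RP} in 1983, and later by a Hamiltonian expansion in \cite{CGNS}. The rigorous results known to us concern the linearized problem \cite{CGLS}, the consistency of a shallow water expansion \cite{CLS}, or model equations. Among the latter, the closest are the theorems on polyatomic chains \cite{GMWZ} and on a semilinear Boussinesq equation with periodic coefficients \cite{BDS}.

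The validity of the KdV approximation for the water wave equations themselves is the problem raised by Bauer, Cummings, and Schneider \cite{BCS}, who study it on a model. To our knowledge it has remained open, with or without surface tension. The obstacle is that the velocity follows the bottom. Its derivative in $x$ is of order $\eps^2$ rather than $\eps^3$, and the usual energy estimates stop at $t\sim\eps^{-2}$. Moreover, periodicity creates new quadratic resonances, which obstruct normal form transformations.

\subsection{Main results of the paper}
We solve this problem for every $\sigma>0$. Put $U=(\eta,u)$, and let $\A$ be the linearization of \eqref{WW} at zero. We call the initial data \emph{prepared} if
$$
\|\A^jU_0\|_{H^1\times H^{-1/2}}\le M\eps^{3/2+j},\qquad j=0,1,2 .
$$
This condition excludes fast oscillations in time of appreciable size.

The first result (Theorem \ref{main1}) says that, over any bottom described in Subsection 0.1, a solution with prepared data exists for a time of order $\eps^{-3}$.

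The second and principal result (Theorem \ref{main2}) concerns a periodic bottom. Let $\rho(x)$ be the surface velocity of the steady flow of unit flux under the rigid lid $y=0$, and let $\langle\cdot\rangle$ denote the mean over the period. The lowest Bloch frequency of $\A$ has an expansion $\omega(k)=ck-\beta k^3+O(k^5)$, where $c=\langle\rho\rangle^{-1/2}$ and $\beta$ is given by \eqref{beta}. Put $\gamma=\frac32c^3\langle\rho^2\rangle$, and let $A_\pm(X,T)$ solve
\begin{equation}\label{KdV}
\pm\,\partial_TA_\pm+\gamma A_\pm\partial_XA_\pm+\beta\,\partial_X^3A_\pm=0,\qquad 0\le T\le T_0 .
\end{equation}
Then the solution of \eqref{WW} with the corresponding prepared data exists on the whole interval $0\le t\le T_0\eps^{-3}$, and
$$
\bigl\|\eta(\cdot,t)-\eps^2A_+(\eps(\cdot-ct),\eps^3t)-\eps^2A_-(\eps(\cdot+ct),\eps^3t)\bigr\|_{H^1(\R)}\le C\eps^{5/2}.
$$
The leading terms are of order $\eps^{3/2}$ in this norm. The profiles need only belong to a Sobolev space, and no nonresonance condition is imposed. The case $\sigma=0$ is not covered; see Remark \ref{limits}.

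\subsection{Method}
In \cite{DSu}, the square root of a periodic operator is expanded near the bottom of the spectrum beyond the principal order. The next term is split into a resonant part, which governs the behavior at long times, and a part that is removed by integration in time. We follow this plan with the quadratic nonlinearity included in the next term. The resonant part gives \eqref{KdV}, and the rest is absorbed by correctors.

The main task is then to control the quasilinear system \eqref{WW} for $t\sim\eps^{-3}$. We never differentiate it in $x$. We differentiate twice in $t$ and use the Hessian of the Hamiltonian as the energy. Time derivatives were used in this role in \cite{DH,BM,MG}, Hamiltonian energy estimates for a periodic model in \cite{BDS}, and the relative energy goes back to \cite{Da}.

The missing factor $\eps$ comes from the threshold. At low frequencies the flux and the Bernoulli head vary slowly, although the velocity does not. This yields an inequality of Gagliardo--Nirenberg type in which $\A$ replaces $\partial_x$ (Condition \ref{cond2}). Together with the energy identity \eqref{Eid}, it shows that the energy grows at the rate $O(\eps^3)$.

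\subsection{Plan of the paper}
Chapter 1 (Sections 1--3) is devoted to an abstract Hamiltonian equation. In Chapter 2 we show that \eqref{WW} is an equation of this type (Section 4) and compute the threshold characteristics of a periodic bottom (Section 5). In Chapter 3 we construct an approximate solution (Section 6) and prove the main theorems (Section 7).

\subsection{Notation}
We write $D=-i\partial_x$, $H^s=H^s(\R)$, and $L_2=L_2(\R)$. A dot stands for the derivative in $t$. The $j$th Fr\'echet derivative of a functional $H$ is denoted by $H^{(j)}$. Constants $C$ and the symbol $O(\cdot)$ never depend on $\eps$, on $t$, or on the auxiliary parameters $n$ and $L$ of Section 2.

\section*{Chapter 1. Abstract operator-theoretic scheme}

\section{Hamiltonian equations near a threshold}

\subsection{The operator $\A$ and the Hamiltonian}
Let $\Hs$ be a real Hilbert space with inner product $(\cdot,\cdot)$ and norm $\|\cdot\|$, and let $\A$ be a skew-adjoint operator in $\Hs$. Put $\Hs_j=\operatorname{Dom}\A^j$ and $\|U\|_j^2=\sum_{i=0}^j\|\A^iU\|^2$. Let $\Pi_n$ be the spectral projection of $-\A^2$ for the interval $[0,n^2]$. Put $\A_n=\Pi_n\A$ and $\A_\infty=\A$. Then $\Pi_n$ commutes with $\A$, and
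\begin{equation}\label{tail}
\|(I-\Pi_n)U\|\le n^{-1}\|\A U\| .
\end{equation}

\begin{condition}\label{cond1}
The functional $H$ is real-analytic near zero in $\Hs_1$, $H(0)=0$, and $H^{(1)}(U)[V]=(\nabla H(U),V)$, where $\nabla H(U)=U+\N(U)$. For $j=1,2$ the map $\N$ is real-analytic from a neighborhood of zero in $\Hs_j$ to $\Hs_j$. Finally, $\N(0)=0$ and $d\N(0)=0$.
\end{condition}

We study the problem
\begin{equation}\label{abs}
\dot U=\A\nabla H(U),\qquad U(0)=U_0 .
\end{equation}
By a solution on $I=[0,t_0]$ we mean a function $U\in C(I;\Hs_1)\cap C^1(I;\Hs)$ with values in the domain of $H$.

\subsection{Estimates for the derivatives of $H$}
Let $\Q=d^2\N(0)$. We introduce the seminorm
$$
|Z|_\flat:=\sup\bigl\{|H^{(3)}(0)[Z,V_1,V_2]|:\ V_i\in\Hs_1,\ \|V_i\|\le1\bigr\},\qquad Z\in\Hs_1 .
$$
It is the norm of the operator $\Q(Z,\cdot)$ in $\Hs$.

\begin{lemma}\label{deriv}
There exists $\delta>0$ such that for $\|U\|_1\le\delta$ we have
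\begin{gather}
\|d\N(U)\|\le C\|U\|_1\le\tfrac12,\qquad \|d\N(U)-\Q(U,\cdot)\|\le C\|U\|_1^2,\label{d2}\\
|H^{(3)}(U)[Z,V_1,V_2]|\le\bigl(|Z|_\flat+C\|U\|_1\|Z\|_1\bigr)\|V_1\|\|V_2\|,\qquad |Z|_\flat\le C\|Z\|_1,\label{d3}\\
|H^{(4)}(U)[Z_1,Z_2,V_1,V_2]|\le C\|Z_1\|_1\|Z_2\|_1\|V_1\|\|V_2\| .\label{d4}
\end{gather}
In \eqref{d2} the operator norms may be taken either in $\Hs$ or in $\Hs_1$.
\end{lemma}

\begin{proof}
We use an observation of Lax \cite{Lax}. Let $T$ be bounded in $\Hs_1$, with norm $\theta$, and symmetric with respect to $(\cdot,\cdot)$. Iterating the inequality $\|TV\|^2\le\|T^2V\|\|V\|$, we get
$$
\|TV\|^{2^j}\le\|T^{2^j}V\|\,\|V\|^{2^j-1}\le\theta^{2^j}\|V\|_1\|V\|^{2^j-1}.
$$
Letting $j\to\infty$, we obtain $\|TV\|\le\theta\|V\|$.

The operators $d\N(U)$, $d^2\N(U)[Z,\cdot]$, and $d^3\N(U)[Z_1,Z_2,\cdot]$ are symmetric, because they represent derivatives of $H$. So are their differences. Hence all the estimates follow from the corresponding ones in $\Hs_1$, which hold by analyticity.
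\end{proof}

The same argument shows that $d\N(U)$ is continuous in $U\in\Hs_1$ in the operator norm of $\Hs$. By \eqref{d2},
\begin{equation}\label{convex}
\tfrac12\|V\|^2\le H^{(2)}(U)[V,V]\le\tfrac32\|V\|^2,\qquad \|U\|_1\le\delta .
\end{equation}
Decreasing $\delta$, we may also assume that $\|\N(U)\|_2\le\frac12\|U\|_2$ for $\|U\|_2\le\delta$.

\subsection{The threshold condition}
The bound $|Z|_\flat\le C\|Z\|_1$ is too rough for elements whose spectrum is close to zero. We require more.

\begin{condition}\label{cond2}
We have
\begin{align}
|U|_\flat&\le C\bigl(\|U\|^{1/2}\|\A U\|^{1/2}+\|\A U\|\bigr),&&U\in\Hs_1,\label{GN1}\\
\|\Q(U,U)\|_2&\le C\bigl(\|U\|^{1/2}\|\A U\|^{1/2}+\|\A U\|_1\bigr)\|U\|_2,&&U\in\Hs_2 .\label{GN2}
\end{align}
\end{condition}

Conditions \ref{cond1} and \ref{cond2} are assumed throughout this chapter.

\subsection{The relative energy}

\begin{lemma}\label{rel}
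Let $n\le\infty$. Suppose that $U,V\in C(I;\Hs_1)\cap C^1(I;\Hs)$ take values in the ball $\|\cdot\|_1\le\delta$, that $\dot V(t)\in\Hs_1$, and that
$$
\dot U=\A_n\nabla H(U),\quad \dot V=\A_n\nabla H(V)+r,\quad
|\dot V|_\flat+(\|U\|_1+\|V\|_1)\|\dot V\|_1\le\kappa .
$$
Then
$$
\|U(t)-V(t)\|\le Ce^{C\kappa t}\Bigl(\|U(0)-V(0)\|+\int_0^t\|r(s)\|\,ds\Bigr).
$$
\end{lemma}

\begin{proof}
Put $R=U-V$ and $\mathcal R=H(U)-H(V)-(\nabla H(V),R)$. By \eqref{convex}, $\frac14\|R\|^2\le\mathcal R\le\frac34\|R\|^2$. Since $\A_n$ is skew, $H(U)$ is constant. Hence
\begin{align*}
\dot{\mathcal R}&=-H^{(2)}(V)[\dot V,R]-(\nabla H(V),\dot U)\\
&=-H^{(2)}(V)[\dot V,R]+\bigl(\A_n\nabla H(V),\nabla H(U)-\nabla H(V)\bigr)\\
&=\int_0^1(1-s)H^{(3)}(V+sR)[\dot V,R,R]\,ds-\bigl(r,\nabla H(U)-\nabla H(V)\bigr).
\end{align*}
By \eqref{d2} and \eqref{d3}, $|\dot{\mathcal R}|\le C\kappa\mathcal R+C\|r\|\mathcal R^{1/2}$. Gronwall's lemma completes the proof.
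\end{proof}

\section{Slow solutions}

\subsection{The truncated equation}
We call $U_0\in\Hs_2$ \emph{prepared} if
\begin{equation}\label{prep}
\|\A^jU_0\|\le M\eps^{3/2+j},\qquad j=0,1,2 .
\end{equation}
From now on, constants may depend on $M$. For $1\le n<\infty$ consider the problem
\begin{equation}\label{trunc}
\dot U=\A_n\nabla H(U),\qquad U(0)=\Pi_nU_0 .
\end{equation}
This is an ordinary differential equation in $\operatorname{Ran}\Pi_n$. Its solution is smooth in $t$ and can be continued as long as $\|U\|_1<\delta$. With $F:=\Pi_n\nabla H(U)=U+\Pi_n\N(U)$, we have
\begin{equation}\label{F}
\dot U=\A F,\qquad \ddot U=\A\dot F,\qquad \dot F=\dot U+\Pi_n\,d\N(U)\dot U .
\end{equation}

First we look at $t=0$. The element $U(0)$ also satisfies \eqref{prep}. By \eqref{GN2},
$$
\|\N(U(0))\|_2\le\tfrac12\|\Q(U(0),U(0))\|_2+C\|U(0)\|_2^3\le C\eps^{7/2}.
$$
Therefore \eqref{F} gives $\|\dot U(0)\|_1\le C\eps^{5/2}$ and $\|\A\dot U(0)\|\le C\eps^{7/2}$. Using \eqref{d2}, we obtain
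\begin{equation}\label{init}
\|\ddot U(0)\|\le\|\A\dot U(0)\|+C\|U(0)\|_1\|\dot U(0)\|_1\le C\eps^{7/2}.
\end{equation}

\subsection{A priori estimates}
Let $L\ge1$. Suppose that on an interval $[0,t_1]$
\begin{equation}\label{boot}
\|U\|_2\le\delta,\qquad \|\ddot U\|\le L\eps^{7/2}.
\end{equation}
In the following calculations $\eps$ is small enough in terms of $M$ and $L$.

Conservation of $H$ and \eqref{convex} give $\|U\|+\|F\|\le C\eps^{3/2}$. Next,
$$
\tfrac12\|\dot U\|^2\le H^{(2)}(U)[\dot U,\dot U]=(\dot F,\A F)=-(\ddot U,F)\le CL\eps^5 .
$$
By \eqref{F} and the choice of $\delta$,
\begin{gather*}
\|\dot U\|_1\le2\|\dot F\|_1\le3\|\dot U\|+2\|\ddot U\|,\qquad
\|U\|_2\le2\|F\|_2\le2\|F\|+2\|\dot U\|_1,\\
\|\A\dot U\|\le\|\ddot U\|+C\|U\|_1\|\dot U\|_1 .
\end{gather*}
Consequently,
\begin{equation}\label{apr}
\|U\|_2\le C\eps^{3/2},\qquad \|\dot U\|_1\le CL^{1/2}\eps^{5/2},\qquad \|\A\dot U\|\le CL\eps^{7/2}.
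\end{equation}

It remains to estimate $\ddot U$. We have $\dddot U=\A_n\ddot G$, where $G=\nabla H(U)$. Hence $(\ddot G,\dddot U)=0$, that is,
$$
H^{(2)}(U)[\ddot U,\dddot U]+H^{(3)}(U)[\dot U,\dot U,\dddot U]=0 .
$$
It follows that the quantity
$$
\mathcal E:=\tfrac12H^{(2)}(U)[\ddot U,\ddot U]+H^{(3)}(U)[\dot U,\dot U,\ddot U]+\eps^7
$$
satisfies an identity which does not contain $\dddot U$:
\begin{equation}\label{Eid}
\dot{\mathcal E}=\tfrac52H^{(3)}(U)[\dot U,\ddot U,\ddot U]+H^{(4)}(U)[\dot U,\dot U,\dot U,\ddot U].
\end{equation}
By \eqref{d3} and \eqref{apr}, the second term in $\mathcal E$ is at most $CL\eps^5\|\ddot U\|$ in absolute value. Thus
$$
\tfrac18\|\ddot U\|^2+\tfrac12\eps^7\le\mathcal E\le\|\ddot U\|^2+2\eps^7 .
$$
From \eqref{d3}, \eqref{d4}, \eqref{apr}, and \eqref{Eid} we get
$$
|\dot{\mathcal E}|\le\tfrac52\bigl(|\dot U|_\flat+CL^{1/2}\eps^4\bigr)\|\ddot U\|^2+CL^{3/2}\eps^{15/2}\|\ddot U\|
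\le C\bigl(|\dot U|_\flat+\eps^3\bigr)\mathcal E .
$$
Together with \eqref{init}, this proves the following statement.

\begin{proposition}\label{apriori}
There exists $C_0=C_0(M)\ge1$ with the following property. Let $L>C_0$, and let $\eps$ be small enough in terms of $M$ and $L$. Then \eqref{boot} holds with strict inequalities at $t=0$. On every interval $[0,t_1]$ on which \eqref{boot} holds, we have \eqref{apr} and
\begin{equation}\label{gron}
\|\ddot U(t)\|\le C_0\eps^{7/2}\exp\Bigl(C_0\int_0^t\bigl(|\dot U(s)|_\flat+\eps^3\bigr)\,ds\Bigr).
\end{equation}
\end{proposition}

The first inequality in \eqref{boot} is improved by \eqref{apr}. So the solution of \eqref{trunc} exists and satisfies \eqref{boot} as long as the right-hand side of \eqref{gron} can be kept strictly below $L\eps^{7/2}$.

\subsection{Existence of slow solutions}

\begin{lemma}\label{limit}
Suppose that for all large $n$ the solutions $U_n$ of \eqref{trunc} satisfy \eqref{boot} and \eqref{apr} on $I=[0,t_0]$. Then they converge in $C(I;\Hs_1)$ to a solution of \eqref{abs}. This solution is unique and satisfies \eqref{apr}.
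\end{lemma}

\begin{proof}
For $n'>n$ the function $V=U_{n'}$ solves $\dot V=\A_n\nabla H(V)+r$ with $r=(I-\Pi_n)\dot U_{n'}$. By \eqref{tail}, $r$ and $U_n(0)-U_{n'}(0)$ tend to zero uniformly as $n\to\infty$. Lemma \ref{rel} shows that $U_n$ is a Cauchy sequence in $C(I;\Hs)$. Since $U_n$ is bounded in $\Hs_2$, it converges in $C(I;\Hs_1)$. Then $\dot U_n=\Pi_n\A\nabla H(U_n)$ converges in $C(I;\Hs)$, and the limit solves \eqref{abs}. Estimates \eqref{apr} pass to weak limits. Uniqueness follows by continuity from Lemma \ref{rel}, with $n=\infty$ and with the solution just constructed as $V$.
\end{proof}

\begin{theorem}\label{exist}
For every $M$ there exist $T_*,\eps_0,C>0$ such that for $\eps\le\eps_0$ and $U_0$ satisfying \eqref{prep}, problem \eqref{abs} has a unique solution on $[0,T_*\eps^{-3}]$. Moreover, $\|U\|_2\le C\eps^{3/2}$ and $\|\dot U\|_1\le C\eps^{5/2}$.
\end{theorem}

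\begin{proof}
Take $L=3C_0$. Under \eqref{boot}, relations \eqref{GN1} and \eqref{apr} give $|\dot U|_\flat\le C_1\eps^3$ with $C_1=C_1(M)$. Choose $T_*$ so that $C_0(C_1+1)T_*\le\ln2$. Then \eqref{gron} yields $\|\ddot U\|\le2C_0\eps^{7/2}$ for $t\le T_*\eps^{-3}$. Hence \eqref{boot} holds on this interval for all $n$, and Lemma \ref{limit} applies.
\end{proof}

\section{Approximation of slow solutions}

We approximate $\nabla H(U)$ rather than $U$. Then only the quadratic part of $\N$ enters the consistency condition. The approximation also removes the restriction on the length of the time interval.

\begin{theorem}\label{stab}
Let $M,T_0>0$ and $I=[0,T_0\eps^{-3}]$. Suppose that $W\in C^1(I;\Hs_2)$ satisfies
\begin{gather}
\|W\|_2\le M\eps^{3/2},\quad \|\dot W\|_1\le M\eps^{5/2},\quad \|\A\dot W\|+\|\A^2W\|\le M\eps^{7/2},\label{W1}\\
\|\dot W-\A W-\Q(W,\dot W)\|\le M\eps^{11/2}.\label{W2}
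\end{gather}
Suppose that $U_0$ satisfies \eqref{prep} and $\|U_0-W(0)\|\le M\eps^{5/2}$. Then for $\eps\le\eps_0(M,T_0)$ problem \eqref{abs} has a unique solution on $I$, and
$$
\|U(t)-W(t)\|\le C\eps^{5/2},\qquad \|U(t)\|_2\le C\eps^{3/2},\qquad t\in I,
$$
where $C=C(M,T_0)$.
\end{theorem}

\begin{proof}
By the inverse function theorem in $\Hs_1$, the equation $\nabla H(V)=W$ has a unique small solution $V\in C^1(I;\Hs_1)$. Since $W=V+\N(V)$ and $\dot W=\dot V+d\N(V)\dot V$, we have
$$
\|V-W\|_1\le C\eps^3,\qquad \|\dot V-\dot W\|_1\le C\eps^4 .
$$
Lemma \ref{deriv} now gives $d\N(V)\dot V=\Q(W,\dot W)+O(\eps^{11/2})$ in $\Hs$. Let $n\ge\eps^{-2}$. By \eqref{tail}, \eqref{W1}, and \eqref{W2},
\begin{equation}\label{res}
\dot V=\A_nW+r=\A_n\nabla H(V)+r,\qquad \|r\|\le C\eps^{11/2}.
\end{equation}
By \eqref{GN1}, $|\dot W|_\flat\le C_2\eps^3$ with $C_2=C_2(M)$. Hence $|\dot V|_\flat\le C\eps^3$.

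Let $U$ solve \eqref{trunc} and satisfy \eqref{boot} on $[0,t_1]\subset I$, with $L$ to be chosen. By \eqref{apr}, Lemma \ref{rel} applies with $\kappa=C\eps^3$. It gives
\begin{equation}\label{close}
\|U-V\|\le C\eps^{5/2},
\end{equation}
where $C$ depends on $M$ and $T_0$, but not on $L$.

Put $Y=\nabla H(U)-W$. Then $\|Y\|\le C\eps^{5/2}$ and $\A_nY=\dot U-\A_nW$. Therefore,
$$
\|\A_nY\|^2\le\|Y\|\,\|\A_n^2Y\|\le\|Y\|\bigl(\|\A\dot U\|+\|\A^2W\|\bigr)\le CL\eps^6 .
$$
By \eqref{res}, $\|\A_nW-\dot W\|\le C\eps^4$, whence $\|\dot U-\dot W\|\le CL^{1/2}\eps^3$. Also $\|\A(\dot U-\dot W)\|\le CL\eps^{7/2}$. Applying \eqref{GN1} to $\dot U-\dot W$, we find that for small $\eps$
$$
|\dot U|_\flat\le C_2\eps^3+CL^{3/4}\eps^{13/4}+CL\eps^{7/2}\le(C_2+1)\eps^3 .
$$
Choose $L=2C_0\exp\bigl(C_0(C_2+2)T_0\bigr)$. Then \eqref{gron} gives $\|\ddot U\|\le\frac12L\eps^{7/2}$. Thus \eqref{boot}, \eqref{apr}, and \eqref{close} hold on the whole of $I$, for all $n\ge\eps^{-2}$. It remains to apply Lemma \ref{limit}.
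\end{proof}

\section*{Chapter 2. The operators of the water wave problem}

\section{The Hamiltonian of the water wave problem}

In this section the bottom need not be periodic.

\subsection{The operator $K(\eta)$}
Put $\Sigma=\R\times(-h_1/2,0)$. Let $\mathcal V$ be the space of functions in $H^1(\Omega_0)$ that vanish on the bottom. Since the depth is bounded, $\|\nabla\Psi\|_{L_2(\Omega_0)}$ is an equivalent norm in $\mathcal V$. Let $\mathcal V_s$, $s\ge0$, be the space of $\Psi\in\mathcal V$ with $\Psi|_\Sigma\in H^{s+1}(\Sigma)$.

Suppose that $u\in H^{s-1/2}$, and that a vector field $f\in H^s(\Sigma)$ vanishes for $y<-h_1/4$. By elliptic regularity near the flat boundary $y=0$, the solution $\Psi\in\mathcal V$ of the problem
\begin{equation}\label{weak}
\int_{\Omega_0}(\nabla\Psi+f)\cdot\nabla v\,dx\,dy=\int_\R u\,v|_{y=0}\,dx,\qquad v\in\mathcal V,
\end{equation}
depends continuously on $(u,f)$ in $\mathcal V_s$. The analogous statement holds for the Dirichlet problem. Hence $K:=K(0)$ is an isomorphism of $H^{s-1/2}$ onto $H^{s+1/2}$ for $s\ge0$. We put $\Lambda=K^{-1}$. The form $\int uKu\,dx=\|\nabla\Psi\|_{L_2(\Omega_0)}^2$ is equivalent to $\|u\|^2_{H^{-1/2}}$.

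The next lemma is of a well-known type; cf.\ \cite{NR,La}. We include the proof because our bottom is rough and does not flatten at infinity.

\begin{lemma}\label{anal}
Let $s>1$. The map $\eta\mapsto K(\eta)$ is analytic from a neighborhood of zero in $H^{s+1/2}$ to the space of bounded operators from $H^{s-1/2}$ to $H^{s+1/2}$.
\end{lemma}

\begin{proof}
Fix a smooth function $\vartheta(y)$ equal to $1$ near $y=0$ and to $0$ for $y<-h_1/4$. Put $\theta=\vartheta(y)\exp\bigl(y(1+D^2)^{1/2}\bigr)\eta\in H^{s+1}(\Sigma)$. For small $\eta$ the map $(x,y)\mapsto(x,y+\theta)$ is a diffeomorphism of $\Omega_0$ onto $\Omega_\eta$. It turns \eqref{stream} into \eqref{weak} with $f=g\nabla\Psi$, where
$$
g=\begin{pmatrix}\theta_y&-\theta_x\\-\theta_x&(\theta_x^2-\theta_y)(1+\theta_y)^{-1}\end{pmatrix}.
$$
Since $H^s(\Sigma)$ is an algebra, $g$ is an analytic function of $\eta$ with values in this space, and it vanishes at $\eta=0$. So $\Psi$ is given by a Neumann series convergent in $\mathcal V_s$. It remains to take the trace.
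\end{proof}

\subsection{Reduction to the abstract scheme}
The Hamiltonian is
$$
H(\eta,u)=\int_\R\Bigl(\tfrac12uK(\eta)u+\tfrac12\eta^2+\sigma\bigl(\sqrt{1+\eta_x^2}-1\bigr)\Bigr)dx .
$$
Its kinetic part is the maximum of $\int u\Psi|_{y=\eta}\,dx-\frac12\int_{\Omega_\eta}|\nabla\Psi|^2$ over all $\Psi$ vanishing on the bottom. The variational derivative of this part is $q$ with respect to $u$, and
$$
\bigl(u\Psi_y-\tfrac12|\nabla\Psi|^2\bigr)\big|_{y=\eta}=\frac{u^2+2\eta_xuq_x-q_x^2}{2(1+\eta_x^2)}
$$
with respect to $\eta$. Thus \eqref{WW} has Zakharov's form
$$
\dot\eta=-\partial_x\frac{\delta H}{\delta u},\qquad \dot u=-\partial_x\frac{\delta H}{\delta\eta}.
$$

Put $B=1-\sigma\partial_x^2$ and
$$
\mathcal X^s=H^{s+1}\times H^{s-1/2},\qquad \mathcal Y^s=H^{s-1}\times H^{s+1/2}.
$$
Since $\sigma>0$, the operator $\Sm=\operatorname{diag}(B,K)$ is an isomorphism of $\mathcal X^s$ onto $\mathcal Y^s$ for $s\ge0$. Let $\Hs$ be the space $\mathcal X^0$ with the inner product $(U,V)=\int\Sm U\cdot V\,dx$, and let
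\begin{equation}\label{Adef}
\A(\eta,u)=(-\partial_xKu,\,-\partial_xB\eta),\qquad \operatorname{Dom}\A=\mathcal X^{3/2}.
\end{equation}
If $\Sm U=(p,q)$ and $\Sm\widetilde U=(\tilde p,\tilde q)$, then $(\A U,\widetilde U)=-\int(q_x\tilde p+p_x\tilde q)\,dx$. This form is antisymmetric. It is bounded in $U\in\Hs$ exactly when $\tilde q_x\in H^1$ and $\tilde p_x\in H^{-1/2}$, that is, when $\widetilde U\in\mathcal X^{3/2}$. So $\A$ is skew-adjoint, and, with equivalent norms,
$$
\Hs_1=\mathcal X^{3/2}=H^{5/2}\times H^1,\qquad \Hs_2=\mathcal X^3=H^4\times H^{5/2}.
$$

We have $\nabla H=\Sm^{-1}(\delta H/\delta\eta,\delta H/\delta u)$, and \eqref{WW} coincides with the equation in \eqref{abs}. For $s=3/2$ and $s=3$ the space $H^{s-1/2}$ is an algebra. By Lemma \ref{anal}, the pair of variational derivatives is therefore analytic from a neighborhood of zero in $\mathcal X^s$ to $\mathcal Y^s$. Its linear part is $\Sm U$. Hence Condition \ref{cond1} is satisfied.

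With each $U=(\eta,u)$ we associate the function $w=\partial_xKu$. The cubic part of $H$ is $\frac12\int\eta(u^2-w^2)\,dx$. Consequently,
\begin{multline}\label{H3}
H^{(3)}(0)[U,U_1,U_2]=\int_\R\bigl(\eta(u_1u_2-w_1w_2)\\
+\eta_1(uu_2-ww_2)+\eta_2(uu_1-ww_1)\bigr)dx,
\end{multline}
\begin{equation}\label{Qform}
\tfrac12\Q(U,U)=\bigl(\tfrac12B^{-1}(u^2-w^2),\ \Lambda(\eta u)+\partial_x(\eta w)\bigr).
\end{equation}

\subsection{Verification of the threshold condition}

\begin{proposition}\label{thr}
The water wave Hamiltonian satisfies Condition \ref{cond2}.
\end{proposition}

\begin{proof}
Let $\chi_0\in C_0^\infty(\R)$ be even and equal to $1$ near zero. Write $U=U^a+U^b$, where $\Sm U^a=(p^a,q^a):=\chi_0(D)\Sm U$. By \eqref{Adef},
$$
\|U^b\|_1\le C\|\A U\|,\qquad \|U^b\|_2\le C\|\A U\|_1,\qquad \|U^a\|_{\mathcal X^s}\le C_s\|U\| .
$$
The functions $p^a$ and $q^a$ have compactly supported Fourier transforms. Their $L_2$-norms are at most $C\|U\|$, and those of their derivatives are at most $C\|\A U\|$. So they are bounded, together with derivatives of any fixed order, by $C\mu$, where $\mu=\|U\|^{1/2}\|\A U\|^{1/2}$.

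By the maximum principle, the stream function with boundary value $q^a$ is bounded by $C\mu$. Schauder estimates near $y=0$ then control $u^a=\Lambda q^a$. Since $\eta^a=B^{-1}p^a$ and $w^a=\partial_xq^a$, we obtain
\begin{equation}\label{sup}
\|\partial_x^l\eta^a\|_{L_\infty}+\|\partial_x^lu^a\|_{L_\infty}+\|\partial_x^lw^a\|_{L_\infty}\le C_l\,\mu,\qquad l\ge0 .
\end{equation}
By \eqref{Qform} and \eqref{sup}, $\|\Q(U^a,U^a)\|_2\le C\mu\|U\|$. The remaining part $\Q(U^b,U+U^a)$ of $\Q(U,U)$ is at most $C\|\A U\|_1\|U\|_2$ in $\Hs_2$. This proves \eqref{GN2}.

Next, $|U^b|_\flat\le C\|\A U\|$ by \eqref{d3}. To estimate $|U^a|_\flat$, we use \eqref{H3} with $U=U^a$. Since $\eta_i\in H^1$ and $u_i,w_i\in H^{-1/2}$, the last two terms are bounded by $C\mu\|U_1\|\|U_2\|$, in view of \eqref{sup}.

For the first term, let $\Psi_i$ be the stream functions of $u_i$ in $\Omega_0$. Put
$$
T_1=\Psi_{1,y}\Psi_{2,y}-\Psi_{1,x}\Psi_{2,x},\qquad T_2=\Psi_{1,x}\Psi_{2,y}+\Psi_{1,y}\Psi_{2,x}.
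$$
Since the $\Psi_i$ are harmonic, $\partial_yT_1+\partial_xT_2=0$. At $y=0$ we have $T_1=u_1u_2-w_1w_2$. Therefore,
$$
\int_\R\eta^a(u_1u_2-w_1w_2)\,dx=\int_\Sigma\bigl(\vartheta'\eta^aT_1+\vartheta\,\eta^a_xT_2\bigr)dx\,dy ,
$$
which is also bounded by $C\mu\|U_1\|\|U_2\|$. This proves \eqref{GN1}.
\end{proof}

\section{The effective characteristics of a periodic bottom}

From now on $h$ has period $1$, except in Subsection 7.1.

\subsection{The operators $\Lambda(k)$}
Let $k\in\R$, and let $f$ be a periodic function. Let $v$ be the function, periodic in $x$, such that $e^{ikx}v$ is harmonic in $\Omega_0$, $v$ vanishes on the bottom, and $v|_{y=0}=f$. Put $\Lambda(k)f=v_y|_{y=0}$. Then
$$
\langle\bar f\,\Lambda(k)f\rangle=\int_{\Omega_0\cap\{0<x<1\}}\bigl(|v_x+ikv|^2+|v_y|^2\bigr)dx\,dy .
$$
So $\Lambda(k)$ is symmetric and positive. The boundary value problem for $v$ is coercive and polynomial in $k$. Hence $\Lambda(k)$ is an analytic family of operators from $H^{s+1}(\R/\mathbb Z)$ to $H^s(\R/\mathbb Z)$ for every $s\ge0$. Also $\overline{\Lambda(k)f}=\Lambda(-k)\bar f$. We put
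$$
\rho=\Lambda(0)1,\qquad c=\langle\rho\rangle^{-1/2},\qquad m(k)=\langle\Lambda(k)1\rangle=c^{-2}+m_2k^2+O(k^4).
$$
Here $\rho$ is smooth and real, $\langle\rho\rangle>0$, and $m(k)$ is real and even.

\subsection{The analytic branch of eigenvalues}
In terms of the flux, the linearized system is $\Lambda\ddot q+P(D)q=0$, where $P(\xi)=\xi^2+\sigma\xi^4$. This leads to the spectral problem
\begin{equation}\label{spec}
P(D+k)\varphi=\lambda\,\Lambda(k)\varphi,\qquad \langle\varphi\rangle=1,
\end{equation}
for a periodic function $\varphi$. For $k=0$ it has the solution $\lambda=0$, $\varphi=1$. The linearization at this point is $(\varphi_1,\lambda)\mapsto P(D)\varphi_1-\lambda\rho$, where $\langle\varphi_1\rangle=0$. It is invertible because $\langle\rho\rangle\ne0$.

The implicit function theorem gives an analytic branch $\lambda(k)$, $\varphi(\cdot,k)$ for $|k|\le k_0$, where $0<k_0<\pi$. By elliptic regularity, $\varphi$ is analytic in $k$ with values in every $H^s(\R/\mathbb Z)$. The number $\lambda(k)$ is real. Complex conjugation and uniqueness show that $\lambda$ is even and $\varphi(\cdot,-k)=\overline{\varphi(\cdot,k)}$.

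The mean value of \eqref{spec} is $P(k)=\lambda\langle\Lambda(k)\varphi\rangle$. Hence $\lambda=c^2k^2+O(k^3)$. The part of \eqref{spec} with zero mean gives
$$
\varphi=1+c^2k^2P(D)^{-1}(\rho-\langle\rho\rangle)+O(k^3).
$$
Let $\rho_j$ be the Fourier coefficients of $\rho$. By the symmetry of $\Lambda(k)$,
$$
\langle\Lambda(k)\varphi\rangle=c^{-2}+(m_2+c^2\mathfrak s)k^2+O(k^3),\qquad
\mathfrak s:=\sum_{j\ne0}\frac{|\rho_j|^2}{P(2\pi j)} .
$$
Decreasing $k_0$ if necessary, we define the odd analytic function $\omega(k)=k\,(\lambda(k)/k^2)^{1/2}$. The relations above show that
\begin{equation}\label{beta}
\omega(k)=ck-\beta k^3+O(k^5),\qquad \beta=\frac c2\bigl(c^2m_2+c^4\mathfrak s-\sigma\bigr).
\end{equation}
The corresponding Bloch waves are described by the functions
\begin{equation}\label{Phi}
\Phi_\pm(\cdot,k)=\Bigl(k^{-1}(D+k)\varphi,\ \pm k^{-1}\omega(k)\Lambda(k)\varphi\Bigr).
\end{equation}
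They are analytic in $k$, and
$$
\Phi_\pm(\cdot,0)=(1,\pm c\rho),\qquad \Phi_\pm(\cdot,-k)=\overline{\Phi_\pm(\cdot,k)} .
$$

\subsection{Modulated Bloch waves}
Let $b(x,k)$ be smooth for $|k|\le k_0$ and periodic in $x$. For $a\in L_2$ with $\operatorname{supp}\hat a\subset[-k_0,k_0]$ we put
$$
(\Op(b)a)(x)=(2\pi)^{-1/2}\int b(x,k)\,\hat a(k)\,e^{ikx}\,dk .
$$
Expanding $b$ in a Fourier series in $x$, we see that for every $l\ge0$
\begin{equation}\label{Op}
\begin{gathered}
\|\Op(b)a\|_{H^l}\le C\|a\|_{L_2},\qquad \|\Op(b)a-b(\cdot,0)a\|_{H^l}\le C\|a_x\|_{L_2},\\
\|\partial_x^l\Op(b)a\|_{L_\infty}\le C\|\hat a\|_{L_1}\le C\|a\|_{L_2}^{1/2}\|a_x\|_{L_2}^{1/2}.
\end{gathered}
\end{equation}
Superposition of the solutions of the cell problems gives $\Lambda\Op(b)=\Op(\Lambda(k)b)$. The operators $\partial_x$ and $B^{\pm1}$ act on $b$ similarly, with $D$ replaced by $D+k$. Therefore \eqref{spec} and \eqref{Phi} imply the following statement.

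\begin{proposition}\label{bloch}
If $a$ is real, then $\Op(\Phi_\pm)a$ is real, and
\begin{equation}\label{inter}
\A\Op(\Phi_\pm)a=\Op(\Phi_\pm)\bigl(\mp i\omega(D)a\bigr).
\end{equation}
The function $w=\partial_xKu$ associated with $\Op(\Phi_\pm)a$ has the form $\Op(b)a$ with $b(\cdot,0)=0$.
\end{proposition}

The last assertion holds because $w$ is minus the first component of \eqref{inter}, and $\omega(0)=0$.

\section*{Chapter 3. The long-wave limit}

\section{Construction of an approximate solution}

\subsection{The amplitudes}
Put $\nu=\frac12c^2\langle\rho^2\rangle$, so that $\gamma=3c\nu$. Let $A_\pm\in C([0,T_0];H^7)$ be real solutions of \eqref{KdV}. Then
$$
A_\pm\in C^1([0,T_0];H^4)\cap C^2([0,T_0];H^1).
$$
In this section, constants may depend on $T_0$ and on the norms of $A_\pm$.

We use the variables $X=\eps x$ and $\tau=\eps t\in[0,T_0\eps^{-2}]$. Let $\chi\in C_0^\infty(-k_0/4,k_0/4)$ be real, even, and equal to $1$ near zero. Put
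$$
\widetilde A_\pm=\chi(\eps D_X)A_\pm,\qquad \fa_\pm(X,\tau)=\widetilde A_\pm(X\mp c\tau,\eps^2\tau).
$$
The nonresonant interactions are collected in the correctors $\fb_\pm$ defined by
\begin{equation}\label{b}
(\partial_\tau\pm c\,\partial_X)\fb_\pm=-\nu\,\partial_\tau\bigl(\fa_+\fa_-+\tfrac12\fa_\mp^2\bigr),\qquad \fb_\pm|_{\tau=0}=0 .
\end{equation}
The following bound on their growth is of the kind used for a flat bottom in \cite{BCL}.

\begin{lemma}\label{secular}
For $j\le2$ and $j+l\le3$ we have
$$
\|\partial_\tau^j\partial_X^l\fa_\pm\|_{L_2}\le C,\qquad \|\partial_\tau^j\partial_X^l\fb_\pm\|_{L_2}\le C\eps^{-1}.
$$
\end{lemma}

\begin{proof}
The first estimate is immediate. By \eqref{b}, it suffices to prove the second one for $j=0$. We consider $\fb_+$; the other sign is treated in the same way. Up to terms of order $\eps^2$ in $H^3$,
$$
\partial_\tau(\fa_-^2)=\tfrac12(\partial_\tau+c\,\partial_X)\fa_-^2,\qquad
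\partial_\tau(\fa_+\fa_-)=c\,(\fa_+\partial_X\fa_--\fa_-\partial_X\fa_+).
$$
We integrate \eqref{b} along the characteristics $X-c\tau=Y$. The omitted terms contribute $O(\eps^2\tau)=O(1)$. The first expression is a total derivative and also contributes $O(1)$.

The second expression and its derivatives up to order three lead to integrals of the form
$$
J(Y)=\int_0^\tau f(Y,\eps^2s)\,g(Y+2cs,\eps^2s)\,ds .
$$
Here $f$ and $g$ are derivatives of $\widetilde A_\pm$ of order at most four, so they are bounded in $C^1([0,T_0];L_2)$. The function
$$
f^*(Y)=\sup_T|f(Y,T)|\le|f(Y,0)|+\int_0^{T_0}|\partial_Tf(Y,T)|\,dT
$$
is therefore bounded in $L_2$, and so is $g^*$. By the Cauchy inequality, $|J(Y)|\le C\tau^{1/2}f^*(Y)\|g^*\|_{L_2}$. Hence $\|J\|_{L_2}\le C\eps^{-1}$.
\end{proof}

Returning to the variables $x$ and $t$, we put
$$
a_\pm(x,t)=\eps^2(\fa_\pm+\eps^2\fb_\pm)(\eps x,\eps t).
$$
Then $\operatorname{supp}\hat a_\pm\subset[-k_0/2,k_0/2]$, and
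\begin{equation}\label{abound}
\|\partial_t^j\partial_x^la_\pm\|_{L_2}\le C\eps^{3/2+j+l},\qquad j\le2,\quad j+l\le3 .
\end{equation}

\begin{lemma}\label{ampl}
Let $F_\pm=\frac32a_\pm^2-a_+a_--\frac12a_\mp^2$. Then
$$
\bigl\|(\partial_t\pm i\omega(D))a_\pm-\nu\,\partial_tF_\pm\bigr\|_{L_2}\le C\eps^{11/2}.
$$
\end{lemma}

\begin{proof}
We work in the variables $X$ and $\tau$, with errors measured in $L_2(dX)$. Put $\ell_\pm=\partial_\tau\pm i\eps^{-1}\omega(\eps D_X)$. We have $\widetilde A_\pm-A_\pm=O(\eps)$ in $H^1$. By \eqref{beta} and \eqref{KdV},
$$
\ell_\pm\fa_\pm=\mp\eps^2\gamma\,\fa_\pm\partial_X\fa_\pm+O(\eps^3)=\tfrac32\eps^2\nu\,\partial_\tau(\fa_\pm^2)+O(\eps^3).
$$
The second equality uses $\gamma=3c\nu$ and $\partial_\tau\fa_\pm=\mp c\,\partial_X\fa_\pm+O(\eps^2)$. Since $|\omega(k)-ck|\le C|k|^3$, equation \eqref{b} and Lemma \ref{secular} give
$$
\eps^2\ell_\pm\fb_\pm=-\eps^2\nu\,\partial_\tau\bigl(\fa_+\fa_-+\tfrac12\fa_\mp^2\bigr)+O(\eps^3).
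$$
We add these relations and replace $\fa_\pm$ by $\fa_\pm+\eps^2\fb_\pm$ in the quadratic terms. By Lemma \ref{secular}, this causes another error $O(\eps^3)$. The return to $x$ and $t$ multiplies the norm of the error by $\eps^{5/2}$.
\end{proof}

\subsection{The residual}
Put
$$
W_0=\Op(\Phi_+)a_++\Op(\Phi_-)a_-,\qquad p=a_++a_-,\qquad q=c\,(a_+-a_-),
$$
and $f_1=\frac12\partial_t(q^2)$, $f_2=\partial_t(pq)$. The Fourier transforms of $f_1$ and $f_2$ are supported in $[-k_0,k_0]$. By \eqref{abound},
\begin{equation}\label{fbound}
\|f_i\|_{L_2}\le C\eps^{9/2},\qquad \|\partial_xf_i\|_{L_2}+\|\partial_tf_i\|_{L_2}\le C\eps^{11/2}.
\end{equation}

We start with the linear terms. Note that $F_++F_-=c^{-2}q^2$ and $F_+-F_-=2c^{-1}pq$. From \eqref{inter}, Lemma \ref{ampl}, and \eqref{Op} we obtain, in $\Hs$,
\begin{equation}\label{lin}
\begin{aligned}
\dot W_0-\A W_0&=\nu\sum_\pm(1,\pm c\rho)\,\partial_tF_\pm+O(\eps^{11/2})\\
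&=\bigl(\langle\rho^2\rangle f_1,\ c^2\langle\rho^2\rangle\rho f_2\bigr)+O(\eps^{11/2}).
\end{aligned}
\end{equation}

Now we turn to the quadratic term. Let $\eta$, $u$, $w$ be the functions associated with $W_0$, and let $j=0,1$. By \eqref{Op}, \eqref{abound}, and Proposition \ref{bloch}, the functions
$$
\partial_t^j(\eta-p),\qquad \partial_t^j(u-\rho q),\qquad \partial_t^jw
$$
are $O(\eps^{5/2+j})$ in every $H^l$. The $j$th time derivatives of $\eta$, $u$, $w$, $p$, and $q$ are $O(\eps^{2+j})$ in $L_\infty$, together with their derivatives in $x$. Hence, in every $H^l$,
$$
\tfrac12\partial_t(u^2-w^2)=\rho^2f_1+O(\eps^{11/2}),\qquad \partial_t(\eta u)=\rho f_2+O(\eps^{11/2}),
$$
and $\partial_t(\eta w)=O(\eps^{11/2})$. Since $\Q(W_0,\dot W_0)=\frac12\partial_t\Q(W_0,W_0)$, relations \eqref{Qform}, \eqref{Op}, and \eqref{fbound} yield
\begin{equation}\label{quad}
\Q(W_0,\dot W_0)=\bigl((B^{-1}\rho^2)f_1,\ (\Lambda(0)\rho)f_2\bigr)+O(\eps^{11/2}).
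\end{equation}

Subtracting \eqref{quad} from \eqref{lin}, we get
$$
\dot W_0-\A W_0-\Q(W_0,\dot W_0)=(b_1f_1,\,b_2f_2)+O(\eps^{11/2}),
$$
where
$$
b_1=\langle\rho^2\rangle-B^{-1}\rho^2,\qquad b_2=c^2\langle\rho^2\rangle\rho-\Lambda(0)\rho .
$$
Both of these periodic functions have zero mean. Indeed, $\langle B^{-1}\rho^2\rangle=\langle\rho^2\rangle$, $c^2\langle\rho\rangle=1$, and $\langle\Lambda(0)\rho\rangle=\langle\rho\,\Lambda(0)1\rangle=\langle\rho^2\rangle$. So the remaining term is nonresonant and can be removed by one more corrector.

Let $\tilde b_i$ be periodic primitives of $b_i$, and put
$$
\Gamma=-\Sm^{-1}(\tilde b_2f_2,\ \tilde b_1f_1),\qquad W=W_0+\Gamma .
$$
By \eqref{Adef} and \eqref{fbound},
$$
\A\Gamma=\bigl(\partial_x(\tilde b_1f_1),\,\partial_x(\tilde b_2f_2)\bigr)=(b_1f_1,\,b_2f_2)+O(\eps^{11/2}).
$$
Moreover, $\|\Gamma\|_2\le C\eps^{9/2}$ and $\|\dot\Gamma\|_2\le C\eps^{11/2}$. Hence $\Q(W,\dot W)-\Q(W_0,\dot W_0)=O(\eps^7)$, and $W$ satisfies \eqref{W2}. Estimates \eqref{W1} follow from \eqref{Op}, \eqref{inter}, and \eqref{abound}.

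Finally, we compare $W$ with the function
\begin{equation}\label{UKdV}
U_{\rm KdV}(x,t)=\eps^2\sum_\pm\bigl(1,\pm c\rho(x)\bigr)\,A_\pm\bigl(\eps(x\mp ct),\eps^3t\bigr).
\end{equation}
By \eqref{Op}, $W=(p,\rho q)+O(\eps^{5/2})$ in $\Hs$. By Lemma \ref{secular}, dropping the correctors $\fb_\pm$ and the cutoff $\chi$ changes $(p,\rho q)$ by $O(\eps^{5/2})$. We have proved the following.

\begin{proposition}\label{approx}
The function $W$ belongs to $C^1([0,T_0\eps^{-3}];\Hs_2)$ and satisfies \eqref{W1} and \eqref{W2} with a constant independent of $\eps$. Moreover, $\|W-U_{\rm KdV}\|\le C\eps^{5/2}$ on this interval.
\end{proposition}

\section{The Cauchy problem for the water wave equations}

Below, $\A$ is the operator \eqref{Adef}, and $\|\cdot\|$ is the energy norm, equivalent to that of $H^1\times H^{-1/2}$. Solutions of \eqref{WW} are understood in the class
$$
C(I;H^{5/2}\times H^1)\cap C^1(I;H^1\times H^{-1/2}).
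$$

\subsection{An arbitrary bottom}
By Section 4, the abstract scheme applies to \eqref{WW}. Theorem \ref{exist} takes the following form.

\begin{theorem}\label{main1}
Let $\sigma>0$, and let $h$ be a Lipschitz function with $0<h_1\le h\le h_2$. For every $M$ there exist $T_*,\eps_0,C>0$ with the following property. If $\eps\le\eps_0$ and $U_0$ satisfies \eqref{prep}, then system \eqref{WW} has a unique solution $U=(\eta,u)$ on $[0,T_*\eps^{-3}]$ with $U(0)=U_0$. On this interval,
$$
\|U(t)\|_{H^4\times H^{5/2}}\le C\eps^{3/2},\qquad \|\dot U(t)\|_{H^{5/2}\times H^1}\le C\eps^{5/2}.
$$
\end{theorem}

\subsection{A periodic bottom}
Combining Theorem \ref{stab} with Proposition \ref{approx}, we obtain the main result of the paper.

\begin{theorem}\label{main2}
Let $\sigma>0$, and let $h$ be a positive Lipschitz function of period $1$. Let $\rho$, $c$, and $\beta$ be as in Section 5, and let $\gamma=\frac32c^3\langle\rho^2\rangle$. Let $T_0>0$, let $A_\pm\in C([0,T_0];H^7(\R))$ be real solutions of \eqref{KdV}, and define $U_{\rm KdV}$ by \eqref{UKdV}.

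For every $M$ there exist $\eps_0,C>0$ with the following property. Suppose that $\eps\le\eps_0$, that $U_0$ satisfies \eqref{prep}, and that
\begin{equation}\label{data}
\|U_0-U_{\rm KdV}(\cdot,0)\|\le M\eps^{5/2}.
\end{equation}
Then system \eqref{WW} has a unique solution on $[0,T_0\eps^{-3}]$ with $U(0)=U_0$, and
$$
\sup_{0\le t\le T_0\eps^{-3}}\|U(\cdot,t)-U_{\rm KdV}(\cdot,t)\|_{H^1\times H^{-1/2}}\le C\eps^{5/2}.
$$
In particular, uniformly in $x\in\R$ and $0\le t\le T_0\eps^{-3}$,
$$
\eta(x,t)=\eps^2A_+\bigl(\eps(x-ct),\eps^3t\bigr)+\eps^2A_-\bigl(\eps(x+ct),\eps^3t\bigr)+O(\eps^{5/2}).
$$
\end{theorem}

If $\beta\ne0$, then \eqref{KdV} is globally well posed in $H^7$ (see \cite{BS}), so $T_0$ is arbitrary. If $\beta=0$, the theorem holds on any closed interval on which the solutions of the resulting Burgers equations remain in $H^7$.

\subsection{Examples and remarks}

\begin{example}
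Every pair of profiles $A_\pm(\cdot,0)\in H^7$ is realized by prepared data. Indeed, by \eqref{Op} and \eqref{inter}, the function $U_0=W_0(0)$ satisfies \eqref{prep} and \eqref{data} for some $M$. The same is true after any perturbation of order $\eps^{7/2}$ in $H^4\times H^{5/2}$.

Over an arbitrary bottom, a flat surface with a slowly varying flux is prepared. Namely, let $U_0=(0,\Lambda q)$ with $q=\eps^2q_0(\eps x)$ and $q_0\in H^4$. Then $\A U_0=(-q_x,0)$ and $\A^2U_0=(0,Bq_{xx})$, so \eqref{prep} holds.
\end{example}

\begin{example}
For constant $h$ we have $\rho=h^{-1}$, $m(k)=k\coth kh$, and $\mathfrak s=0$. Hence
$$
c=\sqrt h,\qquad \gamma=\frac3{2c},\qquad \beta=\frac c2\Bigl(\frac{h^2}3-\sigma\Bigr),
$$
which are the classical coefficients. In general, $\langle\rho^2\rangle\ge\langle\rho\rangle^2$ gives $\gamma\ge3/(2c)$. So the nonlinear term in \eqref{KdV} never vanishes. The term $\mathfrak s$ in \eqref{beta} describes the coupling to the higher Bloch bands.
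\end{example}

\begin{remark}\label{limits}
Surface tension is needed in Subsection 4.2, where $B^{-1}$ gains two derivatives. For $\sigma=0$ the Hessian of $H$ at a state with nonzero velocity is no longer positive at high frequencies, and Condition \ref{cond1} fails. Our constants are therefore not uniform as $\sigma\to0$. The KdV limit for pure gravity waves over a periodic bottom is not settled here, and neither is the case of data that are not prepared.
\end{remark}

\end{document}
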